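\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calY}{\mathcal{Y}}

\title{A superpolynomial lower bound in R\"odl's theorem\\ on triangle-free subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{R\"odl's function} $f(k)$ is the least integer such that every graph of chromatic number at least $f(k)$ has a triangle-free subgraph of chromatic number at least $k$. Complete graphs show that $f(k)=\Omega(k^2\lg k)$, and Steiner recently proved that $f(k)\le\exp(k^{3+o(1)})$. We show that $f$ grows faster than every polynomial:
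\[
f(k)\ge k^{(1/50-o(1))\lg k/\lg\lg k}.
\]
The graphs that give this bound are $K_4$-free.

\medskip\noindent
MSC codes: 05C15, 05C55, 05D40.
\end{abstract}

\section{Introduction}

\emph{R\"odl's function} $f(k)$ is the least integer such that every graph $G$ with $\chi(G)\ge f(k)$ has a triangle-free subgraph $H$ with $\chi(H)\ge k$. Erd\H{o}s and Hajnal asked whether large chromatic number forces a subgraph of large girth and large chromatic number, and R\"odl \cite{Rodl} settled the first case by proving that $f(k)$ exists. Kohlmeyer and Kruer recently showed that the answer is negative for girth five (see \cite{NW}). So $f$ is the only function in the original problem that is finite for all $k$.

Its order of growth is unknown. R\"odl's upper bound is of tower type. Rajendraprasad \cite{Raj}, who used R\"odl's theorem to bound the track number of line graphs from below, pointed out that this is what makes his bound weak for general graphs. Steiner \cite{Steiner} reduced the tower to $\exp(k^{3+o(1)})$. The best earlier lower bound that we know of is $\Omega(k^2\lg k)$, which follows by applying the theorem of Ajtai, Koml\'os and Szemer\'edi \cite{AKS} to subgraphs of complete graphs.

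In this paper we show that no polynomial bound holds, even for $K_4$-free graphs.

\begin{theorem}\label{thmMain}
Let $d\ge3$ and $h=6\cdot d!$. There is a $K_4$-free graph with chromatic number greater than $h^{d/2}/10$ all of whose triangle-free subgraphs are $3h^5$-colourable.
\end{theorem}

Given $k$, take the largest $d$ with $3h^5<k$. Then $\lg h\sim\frac15\lg k$ and $d\sim\lg h/\lg\lg h$, which gives

\begin{corollary}
$f(k)\ge k^{(1/50-o(1))\lg k/\lg\lg k}$.
\end{corollary}

\subsection{Notation and preliminaries}

Graphs are finite and simple, and $\lg$ is the binary logarithm. Subgraphs need not be induced or spanning. The \emph{pull-back} of a subgraph $H$ under a homomorphism consists of the vertices and edges mapped into $H$. It is triangle-free if $H$ is.

Entropy $\Ent$ and mutual information $\Inf$ use natural logarithms. The distance between two distributions is their total variation distance. By Pinsker's inequality it is at most the square root of their relative entropy. We will often use that
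\begin{gather}
\textstyle\sum_i\Inf(F;Y_i)\le\Ent(F)\quad\text{if the $Y_i$ are independent},\label{eqInfo}\\
\Pr[F\ge\E F-\varepsilon]\ge\varepsilon\quad\text{if $0\le F\le1$ and $0<\varepsilon\le1$}.\label{eqMarkov}
\end{gather}

Throughout, $d\ge3$ is fixed and
\[
h=6\cdot d!,\qquad q=\lfloor h^{d/2}/10\rfloor,\qquad a=2h^3,\qquad \ell=h^2.
\]
A \emph{sort} is a binary string of length $\ell$. Sorts are ordered lexicographically. A \emph{fork} is a binary string of length less than $\ell$, and it is \emph{above} the sorts that begin with it. A sort is \emph{left} at the fork $\nu$ if it begins with $\nu0$, and \emph{right} at $\nu$ if it begins with $\nu1$. We apply these words to anything that has a sort. A \emph{comb} is a nonempty set of sorts $j_1<\dots<j_s$ such that, for each $2\le t\le s$, there is a fork at which $j_t$ is right and $j_1,\dots,j_{t-1}$ are all left.

\begin{lemma}\label{lemComb}
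Every $q$-colouring of the sorts has a monochromatic comb of size $h$.
\end{lemma}

\begin{proof}
Let $g(\ell,s)$ be the largest size of a set of sorts with no comb of size $s$. If such a set has a sort beginning with $1$, then its sorts beginning with $0$ contain no comb of size $s-1$. Hence $g(\ell,s)\le g(\ell-1,s)+g(\ell-1,s-1)$, and by induction $g(\ell,h)\le(\ell+1)^h<2^\ell/q$.
\end{proof}

\subsection{Background}

Besides the theorem of Ramsey and the sunflower lemma, we use two published results. The first is the Ne\v{s}et\v{r}il--R\"odl theorem for ordered $K_4$-free graphs with unary relations, applied once for each part and each pair of parts.

\begin{theorem}[Ne\v{s}et\v{r}il, R\"odl \cite{NR}]\label{thmNR}
For every $K_4$-free $h$-partite graph $A$ and every $n$ there is a $K_4$-free $h$-partite graph $W$, with edges only between pairs of parts that are joined in $A$, which has the following property. For every $n$-colouring of the vertices and edges of $W$, there is an induced part-preserving copy of $A$ in which the colour of a vertex or edge depends only on the parts that it meets.
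\end{theorem}

Call a distribution on a finite set $\Omega_1\times\Omega_2$ \emph{connected} if its support is a connected bipartite graph. Its maximal correlation $\varrho$ is then less than $1$. In the next two statements, expectations refer to the $n$-th power of a fixed connected distribution, and the constants do not depend on $n$. The \emph{influence} of a coordinate on a function is the expected variance of the function given all other coordinates.

\begin{theorem}[Mossel {\cite[Theorem 1.14 and Proposition 1.15]{Mossel}}]
For every $\alpha>0$ there are $\delta,\tau>0$ such that $\E[g_1g_2]\ge2\delta$ whenever $g_i:\Omega_i^n\to[0,1]$ have means at least $\alpha$ and no coordinate has influence more than $\tau$ on both.
\end{theorem}

\begin{corollary}\label{corKernel}
For every $\alpha>0$ there are $\delta>0$ and $b$ with the following property. Each $g_1:\Omega_1^n\to[0,1]$ of mean at least $\alpha$ has a set $J$ of at most $b$ coordinates such that $\E[g_1g_2]\ge\delta$ for every $g_2:\Omega_2^n\to[0,1]$ of mean at least $\alpha$ that does not depend on the coordinates in $J$.
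\end{corollary}

\begin{proof}
Let $\tilde g_1$ be the expected value of $g_1$ after each coordinate is resampled with probability $\gamma$. By the Efron--Stein decomposition, $|\E[(g_1-\tilde g_1)g_2]|\le\max_t\varrho^t(1-(1-\gamma)^t)\le\delta$ for small $\gamma$, and the influences on $\tilde g_1$ sum to at most $1/\gamma$. Let $J$ consist of the coordinates with influence more than $\tau$ on $\tilde g_1$.
\end{proof}

Several other ideas are borrowed. As in Zykov's construction \cite{Zykov}, each of our vertices records a choice of lower neighbours. Our use of powers of cliques, analysed through influences, follows Dinur, Mossel and Regev \cite{DMR}. We also use hat guessing on complete bipartite graphs \cite{BHKL,GG}, which appears in the Ramsey colourings behind Steiner's upper bound as well.

\section{Triangle-free subgraphs of small chromatic number}

At each fork, our graph has many disjoint blocks on the left and one part on the right. Given a triangle-free subgraph, we spend $a$ new colours on a \emph{selected} part of each block, and $2h$ more on the right vertices that have an unselected neighbour. What remains on the two sides can then share a palette. This gives the upper bound in Theorem~\ref{thmMain}.

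The lower bound has three ingredients. By Corollary~\ref{corKernel}, a colouring of the whole graph can exploit only boundedly many selections at a time. By hat guessing, there are blocks in which these selections behave as if they came from successive random colourings. Finally, successive random colourings cannot destroy a suitable Ramsey gadget.

\subsection{A guessing lemma}

\begin{lemma}\label{lemHat}
Let $X,C$ be finite nonempty sets and $L\ge1$. There are $n$ and $g:X^n\to C^n$ with the following property. For each nonempty $\calY\subseteq X^n$ with $|\calY|\le L$, there are a surjection $p:\calY\to[t]$ and a map $i:C^t\to[n]$ such that, for all $x\in\calY$ and $o\in C^t$,
\begin{enumerate}[(i)]
\item $g(x)_{i(o)}=o_{p(x)}$, and
\item $x_{i(o)}$ depends only on $p(x)$ and $o_1,\dots,o_{p(x)-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may concatenate several maps $g$, so it suffices to treat lists $x^1,\dots,x^L$ of exactly $L$ words. Think of $x^l$ as known only to player $l$.

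\emph{Step 1. For any finite alphabet there is a finite set of coordinates, each with an owner who makes a guess from his own word, such that some owner always guesses all $L$ letters at his coordinate correctly.}

First take two players, with alphabets $X_1,X_2$. Use a set $I$ of $|X_2|$ coordinates owned by the second player, and a coordinate owned by the first for each map $F:X_1^I\to X_2$. At $F$, the first player guesses that $x^2_F=F(x^1|_I)$. Given $x^2$, fewer than $|X_2|$ values of $x^1|_I$ make all these guesses wrong, since otherwise some $F$ maps them onto $X_2$. The second player lists these values, and guesses according to the $s$-th of them at the $s$-th coordinate of $I$. So some guess is right.

For $L>2$, use a set of rows, each a copy of the two-player system. By induction, with whole rows as letters, in some row one of the first $L-1$ players guesses all their letters. In every row, its owner uses his guess to act for these $L-1$ players in the two-player system with player $L$.

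\emph{Step 2.} A \emph{rule} $\theta$ assigns an element of $C$ to each tuple $(p,\xi_1,\dots,\xi_s)$, where $p:[L]\to[t]$ is a surjection, $1\le s\le t$ and $\xi_1,\dots,\xi_s\in X$. If player $l$ applies a map $g_l:X^n\to C^n$, say that coordinate $i$ \emph{follows} $\theta$ when, for some $p$ and $\xi\in X^t$,
\[
x^l_i=\xi_{p(l)}\quad\text{and}\quad g_l(x^l)_i=\theta(p,\xi_1,\dots,\xi_{p(l)})\qquad\text{for all }l.
\]
We claim that for each $\theta$ there are $g_1,\dots,g_L$ for which some coordinate always follows $\theta$ with a bijective $p$. This is clear for $L=1$. By induction, for each $l$ the other players have such maps for the restriction of $\theta$ to bijections with $p(l)=L$. Pad these to a common length, and apply Step~1 with rows of that length as letters. In a row owned by $l$, the other players use these maps. From his guess, player $l$ finds a coordinate and an order in which they follow the rule, and answers there as $\theta$ prescribes.

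\emph{Step 3.} Next, for each $\theta$ a single map $g=g_1=\dots=g_L$ suffices, if $p$ need not be bijective. By induction and concatenation, take an initial set of coordinates that works for $L-1$ players and all rules. If two words agree there, treat their players as one. Otherwise the $L$ initial segments are distinct, and serve as names. For each list of $L$ distinct names, append a copy of the system from Step~2 in which a word with the $l$-th name is treated by $g_l$.

\emph{Step 4.} Concatenate these maps over all rules, and fix $x^1,\dots,x^L$. For each surjection $p:[L]\to[t]$, let two opponents alternately name $\xi_1\in X$, $o_1\in C$, \dots, $\xi_t\in X$, $o_t\in C$. The first wins if some coordinate $i$ has $x^l_i=\xi_{p(l)}$ and $g(x^l)_i=o_{p(l)}$ for all $l$. Winning strategies of the second for all $p$ would form a rule that no coordinate follows. So the first has a winning strategy for some $p$, and it gives the map $i(o)$.
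\end{proof}

We call $p(x)$ the \emph{seat} of $x$, and $x_{i(o)}$ the \emph{input} of this seat.

\subsection{The construction}

The graph depends on integers $D,M,L$, which will be chosen in Section~\ref{secLower}.

A \emph{rank} is a pair $(j,e)$, where $j$ is its sort and $e\in[D]$. Ranks are ordered lexicographically. A \emph{shape} is a $K_4$-free graph $A$ on a set of ranks whose sorts form a comb of size at most $h$, with no edges between ranks of equal sort. Let $A^-$ be $A$ without its last rank.

We define a rooted tree $T_\rho$ for each rank $\rho$, by induction. The root has rank $\rho$. For every shape $A$ with at least two vertices and last rank $\rho$, the root has an \emph{$A$-child}, which is the root of a copy of $T_{\rho'}$, where $\rho'$ is the last rank of $A^-$. We write $y_A$ for the $A$-child of a node $y$. The \emph{$A$-path} of $y$ is $y,y_A,(y_A)_{A^-},\dots$, and has one node for each rank in $A$. We declare $y$ \emph{adjacent} to those nodes of its $A$-path whose ranks are neighbours of its own rank in $A$. This is done for all $y$ and $A$. Thus each $A$-path induces a copy of $A$ in the adjacency graph.

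For each fork $\nu$ we will define a number $n_\nu$, a finite set $\calB_\nu$ of \emph{samples}, and, for $B\in\calB_\nu$, which vertices left at $\nu$ are \emph{$B$-selected}. A \emph{labelling} of $T_\rho$ gives each node
\begin{itemize}
\item a \emph{tag} in $[M]$,
\item an \emph{index} in $[n_\nu]$ for each fork $\nu$ above it, and
\item a \emph{word} $z_\nu:\calB_\nu\to[2h]$ for each fork $\nu$ at which it is right.
\end{itemize}
We impose two conditions.
\begin{enumerate}[(a)]
\item If a node is left at $\nu$ and $\nu$ is above its parent, then the two have the same index at $\nu$.
\item If two adjacent nodes are right at $\nu$, then their words $z_\nu$ differ at every sample.
\end{enumerate}
A \emph{vertex} is obtained from a labelling by erasing letters, from the leaves upwards. At a node $y$ that is right at $\nu$, the letter $z_\nu(B)$ is replaced by $*$ if every adjacent descendant of $y$ that is left at $\nu$ is the root of a $B$-selected vertex. Labellings with the same result give the same vertex. The subtree at any node of a vertex is again a vertex. The graph $G$ joins each vertex to the subtrees at the nodes adjacent to its root, which we call its \emph{lower neighbours}. The sort, tag, indices and words of a vertex are those of its root.

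It remains to treat the forks, which we do in increasing order of the sort $\nu10\cdots0$. When we reach $\nu$, the vertices of smaller sorts are already defined, apart from the ranges of the indices at untreated forks. For a vertex left at $\nu$, the untreated forks that occur are $\nu$ and those $\kappa$ for which $\nu$ begins with $\kappa0$. By (a), the index at each of them is constant throughout the vertex. Fixing these indices gives an induced subgraph, called a \emph{$\nu$-block}. Resetting them to $1$ identifies all $\nu$-blocks with one finite graph, because selection at a fork never refers to indices at later forks.

Let $X$ be the set of triangle-free spanning subgraphs of this graph, and let $C$ be the set of maps $[M]\to[a]$. Take $n_\nu$ and $g_\nu$ from Lemma~\ref{lemHat}, and put $\calB_\nu=X^{n_\nu}$. Given a sample $B$ and a $\nu$-block with index $i$ at $\nu$, colour each vertex of the block by applying $g_\nu(B)_i$ to its tag. A vertex of the block is \emph{$B$-selected} if no edge of $B_i$ joins it to a lower neighbour of the same colour. This completes the definition of $G$.

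Let $G'$ be the subgraph of $G$ induced on the vertices whose nodes have distinct tags.

\begin{theorem}\label{thmUpper}
The graph $G'$ is $K_4$-free, and every triangle-free subgraph of $G$ is $3h^5$-colourable.
\end{theorem}

\begin{proof}
Consider a clique of $G'$ and its vertex $y$ of largest sort. The other vertices are subtrees of $y$, at nodes determined by their tags. Of any two of these nodes, one is an adjacent descendant of the other. So the clique lies on one $A$-path, and $A$ is $K_4$-free.

For a binary string $\sigma$, a \emph{$\sigma$-cell} is a set of all vertices whose sorts begin with $\sigma$ and which have prescribed indices at the forks $\kappa$ for which $\sigma$ begins with $\kappa0$. Let $H$ be a triangle-free spanning subgraph of $G$. We show by downward induction on $|\sigma|$ that $H$ can be coloured on each $\sigma$-cell with $1+(\ell-|\sigma|)(a+2h)$ colours. If $|\sigma|=\ell$, the cell is independent.

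A $\nu$-cell consists of $n_\nu$ blocks, with no edges between them, and one $\nu1$-cell. The restrictions of $H$ to the blocks form a sample $B$. Colour the $B$-selected vertices by $g_\nu(B)$, using $a$ new colours. Colour each vertex of the $\nu1$-cell with $z_\nu(B)\ne*$ by that letter, using $2h$ further new colours. Both colourings are proper for $H$, the second by (b). By the erasure rule, no edge joins an uncoloured vertex of a block to an uncoloured vertex of the $\nu1$-cell. So we may finish by induction, using one palette for all these smaller cells. Finally, $1+\ell(a+2h)\le3h^5$.
\end{proof}

The rest of the paper shows that $\chi(G')>q$ for suitable $D,M,L$.

\subsection{A Ramsey gadget}

The next lemma says that colours need to coincide only where we gain a factor $h$ in density.

\begin{lemma}\label{lemRound}
Let $\psi_1,\dots,\psi_h:[a]\to[0,1]$ have positive means $m_1,\dots,m_h$. There are $I\subseteq[h]$ and $b_1,\dots,b_h\in[a]$ such that $b_i\ne b_{i'}$ for distinct $i,i'$ not both in $I$, and
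$\prod_i\psi_i(b_i)\ge h^{|I|}\prod_i m_i$.
\end{lemma}

\begin{proof}
Let $I$ consist of those $i$ for which some $b_i$ has $\psi_i(b_i)\ge2hm_i$, and fix these colours. For $i\notin I$, each colour carries less than $1/h^2$ of the sum of $\psi_i$. Let $\pi_i$ be the distribution proportional to $\psi_i$ on the colours not yet used. Its values are at most $1/(h^2-h)\le1/h$. So the $\pi_i$ form a fractional matching, and there is a random choice of distinct colours $b_i$, $i\notin I$, with these marginals. Since $\Ent(\pi_i)\le\ln a$,
\[
\E\ln\psi_i(b_i)\ge\ln\big(m_i(1-|I|/h^2)\big).
\]
The lemma follows, as $(1-|I|/h^2)^h\ge2^{-|I|}$.
\end{proof}

\begin{lemma}\label{lemGadget}
For every $R\ge1$ there are $\zeta\le1/(20q)$ with $1/\zeta$ a positive integer, a $K_4$-free $h$-partite graph $W$, and upward closed sets $\calF_0,\dots,\calF_R\subseteq[0,1]^{V(W)}$ such that the following hold.
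\begin{enumerate}[(i)]
\item The constant vector $1/(5q)$ lies in $\calF_0$.
\item Every vector in $\calF_R$ is positive at both ends of some edge.
\item Let $t<R$, let $H\subseteq W$ be triangle-free, and let $\varphi_v:[a]\to[0,1]$, $v\in V(W)$, be functions whose vector of means lies in $\calF_t$. Then there is $b:V(W)\to[a]$, proper on $H$ and using at most two colours on each part, such that every $g\in[0,1]^{V(W)}$ with $g_v\ge\varphi_v(b(v))-\zeta$ for all $v$ lies in $\calF_{t+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=(5q)^{-h}/2$, and take $\zeta<\beta/2$ so small that $(1-2\zeta/\beta)^{2h}\ge2^{-1/R}$. For a graph $P$ on $[h]$, let $W_0(P)$ be the disjoint union of all cliques of $P$ of size at most three, regarded as an $h$-partite graph. Let $W_{t+1}(P)$ be given by Theorem~\ref{thmNR}, with $(1+1/\zeta)^a$ colours, for the disjoint union of $W_0(P)$ and all $W_t(P')$ with $P'$ a spanning subgraph of $P$. Put $W=W_R(K_h)$.

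A vector belongs to $\calF_t$ if there are triangle-free graphs $P_1,\dots,P_t$ on sets $I_1,\dots,I_t\subseteq[h]$, and numbers $m_i\in(0,1]$ with
\begin{equation}\label{eqPotential}
\prod_i m_i\ge(5q)^{-h}\,2^{-t/R}\,h^{|I_1|+\dots+|I_t|},
\end{equation}
such that the vector is at least $m_i$ on the $i$-th part of some induced part-preserving copy of $W_{R-t}(P)$, for all $i$. Here $P$ is $K_h$ with the edges of $P_1,\dots,P_t$ removed. Property (i) is immediate.

For (ii), inequality \eqref{eqPotential} gives $\sum_s|I_s|\le hd/2$. So at least $h/2=3\cdot d!$ elements of $[h]$ lie in at most $d$ of the sets $I_s$. An edge-coloured complete graph with no monochromatic triangle and at most $d$ colours at each vertex has at most $n(d)\le e\cdot d!$ vertices. Indeed, splitting the neighbours of a vertex by colour gives $n(d)\le1+d\,n(d-1)$, and $n(0)=1$ (compare \cite{GLST}). Hence $P$ has an edge, and so does $W_0(P)$.

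For (iii), note that every $m_i\ge\beta$. In the copy of $W_{R-t}(P)$, colour each edge by whether it is in $H$, and each vertex $v$ by $\varphi_v$ rounded down to multiples of $\zeta$. In the copy given by Theorem~\ref{thmNR}, the $i$-th part carries a single function $\psi_i$, of mean at least $m_i-\zeta$, and the edges of $H$ are exactly those lying over some graph $P^*\subseteq P$. As this copy contains $W_0(P)$, the graph $P^*$ is triangle-free.

Apply Lemma~\ref{lemRound}, and put $I_{t+1}=I$ and $P_{t+1}=P^*[I]$. Give colour $b_i$ to the $i$-th part of the copy of $W_{R-t-1}(P-E(P_{t+1}))$. Colour all other vertices of $W$ with $h$ further colours, one for each part. This is proper on $H$. We have $\prod_i\psi_i(b_i)\ge h^{|I|}(1-2\zeta/\beta)^h\prod_i m_i\ge\beta/2$. So the numbers $\psi_i(b_i)-\zeta\ge(1-2\zeta/\beta)\psi_i(b_i)$ satisfy \eqref{eqPotential} for $t+1$.
\end{proof}

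\subsection{Successive random colourings}

We will study parts of $G$ in which only the tags vary. For a sort $j$, the \emph{skeleton} $\Sigma_j$ is a rooted tree defined like $T_\rho$, with combs in place of shapes. Its root has sort $j$. For every comb $\gamma$ with last sort $j$ and $2\le|\gamma|\le h$, the root has a $\gamma$-child, which is the root of a copy of $\Sigma_{j'}$, where $j'$ is the penultimate sort of $\gamma$. In the adjacency graph of $\Sigma_j$, every $\gamma$-path is a clique. A \emph{spine} is a $\gamma$-path of the root with $|\gamma|=h$.

The graph $\Gamma_m=\Gamma_m(j)$ has a \emph{class} $V_{u,\rho}$ of vertices for each node $u$ of $\Sigma_j$ and each rank $\rho$ of the same sort. This class is a copy of the set of all assignments of tags in $[m]$ to the nodes of $T_\rho$, and we say that it lies \emph{over} $u$. For $y\in V_{u,\rho}$, the tagged subtree $y_A$ is a vertex over $u$ if it has the same sort as $y$, and otherwise a vertex over the child of $u$ given by the comb of $A$. In this way every node of $y$ is a vertex of $\Gamma_m$. We join $y$ to the nodes adjacent to its root. Adjacent vertices lie over adjacent nodes of $\Sigma_j$.

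A subgraph $H\subseteq\Gamma_m$ and a map $c:[m]\to[a]$ define weights as follows. Given a vertex $y$, pull $H$ back to the adjacency graph of its tree, and colour each node by applying $c$ to its tag. Let $y$ have an $A$-child, where $A$ has $s$ sorts. If $y\notin V(H)$, let $\Lambda(y,A)=[a]$. Otherwise let $\Lambda(y,A)$ be the set of colours which, if given to the root, make it differ from its $H$-neighbours on its $A$-path and leave at most $2s$ colours on the nodes of $H$ on that path. Put
\[
w(y)=\prod_A\frac{a\cdot\mathbf 1[c(y)\in\Lambda(y,A)]}{|\Lambda(y,A)|}\,w(y_A),
\]
where $0/0=0$ and an empty product is $1$. Weights are bounded independently of $m$, and $w(y)=1$ if no node of $y$ is in $H$.

If $w(y_A)>0$, then $\Lambda(y,A)$ is nonempty. Indeed, the nodes of $H$ of smaller sorts on the path carry at most $2s-2$ colours. If a node of $H$ on the path below the root has some other colour, then that colour is in $\Lambda(y,A)$. Otherwise every unused colour is.

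Suppose that the nodes of $y$ get independent uniform colours. Averaging the $A$-th factor of $w(y)$ over the root colour gives $w(y_A)$. By induction and symmetry between the colours, each factor has mean $1$ given the root colour. The factors are independent given that colour, so
\begin{equation}\label{eqWeights}
\E[w(y)\mid c(y)]=1,\qquad\E[w(y)\mid\text{the colours in }y_A]=w(y_A).
\end{equation}

A \emph{fair play} is a random sequence $H_1,c_1,\dots,H_R,c_R$ in which each $H_t\subseteq\Gamma_m$ is triangle-free and each $c_t:[m]\to[a]$ is uniform and independent of everything before it. Let $w_t$ be the weight defined by $(H_t,c_t)$. For a set $U$ of vertices, let $\mu_u(U)$ be the average of $\mathbf1_U\,w_1\cdots w_R$ on $V_{u,\rho}$, averaged over the $D$ ranks $\rho$.

\begin{lemma}\label{lemFair}
For every $R$ there is $D$ such that the following holds with probability $1-o(1)$ as $m\to\infty$, uniformly over all $j$ and all fair plays. Each $\mu_u$ has total mass at least $0.9$, and for every independent set $U$, every spine has a node $u$ with $\mu_u(U)<1/(2q)$.
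\end{lemma}

\begin{proof}
Take $\zeta,W,\calF_t$ from Lemma~\ref{lemGadget}, and number the vertices of $W$ as $1,\dots,N$, part by part. Put $\varepsilon_t=(\zeta/(4a))^{N(t+1)}$ and $\lambda=\ln(1+2/\zeta)$. Choose $D_0$ with $N\sqrt{\lambda/D_0}<\varepsilon_R$, and let $D=7qND_0$. On each class, let $\mu^t$ be the measure with density $w_1\cdots w_t$ with respect to the uniform distribution.

\emph{Step 1. With probability $1-o(1)$, each $\mu^t$ has mass $1+o(1)$, and its image under each map $y\mapsto y_A$ is within $o(1)$ of $\mu^t$.}

Fix $y'$, and let $\omega_t(y')$ be the average of $w_1\cdots w_t$ over the $y$ in a given class with $y_A=y'$. Condition on the play before $c_t$ and on the values of $c_t$ at the tags of $y'$. For all but an $O(1/m)$ fraction of these $y$, and of pairs of them, the remaining tags are distinct and do not occur in $y'$. By \eqref{eqWeights}, the mean square of $\omega_t(y')-\omega_{t-1}(y')w_t(y')$ is therefore $O(1/m)$. Induction on $t$ gives the second assertion. The first is proved in the same way, without fixing $y'$.

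\emph{Step 2.} Fix a spine $u_1,\dots,u_h$, in increasing order of sorts. Fix sets $\Theta_1<\dots<\Theta_N$ of $D_0$ ranks each, where the ranks in $\Theta_v$ have the sort of $u_i$ if $v$ is in the $i$-th part of $W$. Call the corresponding classes over the spine \emph{marked}. Choose $\rho_v\in\Theta_v$ independently and uniformly, and let $A_v$ be the copy of $W[\{1,\dots,v\}]$ on $\rho_1,\dots,\rho_v$. Take $y_N$ according to $\mu^t$ on $V_{u_h,\rho_N}$, and put $y_{v-1}=(y_v)_{A_v}$. This defines a measure $\pi_t$ on paths. Call a path \emph{$t$-good} for $g:V(\Gamma_m)\to[0,1]$ if $(g(y_v))_v\in\calF_t$. We will prove the following by induction on $t$.

\begin{quote}
$(*_t)$ For each fixed $\alpha>1/(4q)$, with probability $1-o(1)$, for every $g$ with $\int g\,d\mu^t\ge\alpha$ on all marked classes, the $t$-good paths have $\pi_t$-measure at least $\varepsilon_t$.
\end{quote}

This implies the lemma. Indeed, suppose that $\mu_{u_i}(U)\ge1/(2q)$ for all $i$. By Step~1, at least $D/(7q)$ classes over each $u_i$ have $\mu^R(U)\ge1/(3q)$. Choose the marked classes among these; the number of possible choices is bounded. Then $(*_R)$ for $g=\mathbf1_U$ and Lemma~\ref{lemGadget}(ii) give an edge in $U$.

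Below, $F$ denotes $g$ rounded up to a multiple of $\zeta/2$, so that its entropy is always at most $\lambda$.

For $t=0$, the children of a uniform vertex $y$ of a class are independent, so $\sum_A\Inf(F(y);y_A)\le\lambda$ by \eqref{eqInfo}. The $D_0$ choices of $\rho_{v-1}$ give distinct shapes $A_v$. Hence $\Inf(F(y_v);y_{v-1})\le\lambda/D_0$ on average over the ranks. Since $y_{v-1}$ determines $y_1,\dots,y_{v-2}$, the variables $F(y_v)$ are on average within $N\sqrt{\lambda/D_0}$ of being independent. By \eqref{eqMarkov}, all $g(y_v)$ are at least $\alpha-\zeta\ge1/(5q)$ with probability at least $(\zeta/2)^N-\varepsilon_R\ge\varepsilon_0$. This proves $(*_0)$.

\emph{Step 3.} Suppose that $(*_{t+1})$ fails for some $\alpha$. Then there are $\eta>0$ and, for infinitely many $m$, a history up to $H_{t+1}$ with the following properties. The conclusions of Step~1 hold for $\mu^t$; the conclusion of $(*_t)$ holds for a fixed $\alpha'\in(1/(4q),\alpha)$; and at least an $\eta$ fraction of the maps $c=c_{t+1}$ admit a counterexample $g$. Fix this history and one $g$ for each such $c$. From now on the only randomness is in $c$, which is uniform among these maps. Let $Y(y)$ be the list of values of $c$ and $F$ at all nodes of $y$.

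We condition $c$ further, by the method of \cite{RT}. A \emph{probe} consists of one uniform vertex from each class. Take independent probes, and let $Z_i$ list $Y$ on the $i$-th probe. The entropies $e_n=\Ent(Z_{n+1}\mid Z_1,\dots,Z_n,\text{the probes})$ are bounded and nonincreasing. Let $K$ be a constant larger than the number of children of any node. For some $n\le\ln m$ we have $e_n-e_{n+K}=o(1)$. Given the probes and $Z_1,\dots,Z_n$, the joint law of the next $K$ lists then has expected relative entropy at most $K(e_n-e_{n+K})=o(1)$ from the product of its marginals. Also, the conditional entropy of $c$ is $m\ln a-O(\ln m)$, so $c$ is nearly uniform at a typical tag.

The tag and the children of a uniform vertex can be taken from distinct probes. So we can fix the first $n$ probes, and condition on values of their lists, so that all but an $o(1)$ fraction of the vertices $y$ in each class have the following property.
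\begin{equation}\label{eqIdeal}
\text{Up to distance $o(1)$, $c(y)$ and the lists $Y(y_A)$ are independent, and $c(y)$ is uniform.}
\end{equation}
Call a vertex \emph{regular} if \eqref{eqIdeal} holds at all its nodes. The other vertices have uniform measure $o(1)$, and hence $\mu^t$-measure $o(1)$.

\emph{Step 4.} Let $Q_y$ be the law of $Y(y)$ weighted by $w_{t+1}(y)$ and normalised. For regular $y$, the normalising factor is $1+o(1)$, and the following hold under $Q_y$ up to distance $o(1)$.
\begin{itemize}
\item $Y(y_A)$ has law $Q_{y_A}$, and given this list, $c(y)$ is uniform on $\Lambda(y,A)$.
\item $c(y)$ is uniform, and given $c(y)$, the lists $Y(y_A)$ are independent.
\end{itemize}
These statements are exact if \eqref{eqIdeal} is exact at all nodes, by the computation giving \eqref{eqWeights}. The approximate versions follow by continuity, since the lists have bounded size.

Put $\Delta(y,A)=\Inf(F(y);Y(y_A)\mid c(y))$ and $\varphi_y(b)=\E[F(y)\mid c(y)=b]$, both under $Q_y$, and set them to $0$ if $y$ is not regular. By \eqref{eqInfo}, $\sum_A\Delta(y,A)\le\lambda+o(1)$. By Step~1, under $\pi_t$ the vertex $y_v$ has law $\mu^t$ up to $o(1)$, whatever the other ranks are. So the $\pi_t$-average of $\Delta(y_v,A_v)$ is at most $\lambda/D_0+o(1)$.

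Fix a path with $y_N$ regular. By Pinsker's inequality and induction along the path, the law of $(c(y_v),F(y_v))_v$ under $Q_{y_N}$ is within $\sum_{v\ge2}\sqrt{\Delta(y_v,A_v)}+o(1)$ of the following law. First choose $c(y_1)$ uniformly, and each subsequent $c(y_v)$ uniformly from $\Lambda(y_v,A_v)$. Then choose the $F(y_v)$ independently, each from $Q_{y_v}$ conditioned on $c(y_v)$.

Let $g'(y)$ be the mean of $\varphi_y$. For regular $y$ it equals $\E[F(y)w_{t+1}(y)]+o(1)$, so $\int g'\,d\mu^t\ge\alpha-o(1)$ on marked classes. By $(*_t)$, the paths that are $t$-good for $g'$ have measure at least $\varepsilon_t$. On such a path, apply Lemma~\ref{lemGadget}(iii) to the pull-back of $H_{t+1}$. The law just described produces the resulting colouring $b$ with probability at least $a^{-N}$. Given this, by \eqref{eqMarkov}, it has $F(y_v)\ge\varphi_{y_v}(b(v))-\zeta/2$ for all $v$ with probability at least $(\zeta/2)^N$. These values of $F$ make the path $(t+1)$-good for $g$. Therefore
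\[
\E\,\pi_{t+1}(\text{paths that are $(t+1)$-good for }g)\ge\varepsilon_t\Big(\frac{\zeta}{2a}\Big)^N-N\sqrt{\lambda/D_0}-o(1)>\varepsilon_{t+1}.
\]
This is impossible, since $g$ is always a counterexample.
\end{proof}

\subsection{Ordering the colourings}

The colourings supplied by Lemma~\ref{lemHat} will not form a fair play, since a graph can depend on blocks that are chosen later. We now repair this.

A \emph{staged system} has stages $1,\dots,S$, each with a finite ordered set of seats. The seats $p$ have independent uniform colourings $c_p:[M]\to[a]$. Each seat also has a \emph{label}, which is determined by the colourings of the earlier seats of its own stage and the colourings of all later stages. A random set $P$ of seats is \emph{admissible} if its part in each stage is determined by the colourings of the earlier stages.

\begin{lemma}\label{lemOrder}
Fix $S,R,m$, a finite set $\calH$ and $\delta>0$. Consider a staged system with labels $\lambda_p:[M]^m\to\calH$, and an admissible set $P$ of at most $R$ seats. For a fixed outcome of the system, let $\iota:[m]\to[M]$ be uniform, and put $Z_p=(\lambda_p(\iota),c_p\circ\iota)$. With probability $1-o(1)$ as $M\to\infty$, uniformly over all such systems, $P$ has an ordering in which every $p$ satisfies
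\begin{equation}\label{eqFresh}
\Ent\big(c_p\circ\iota\mid\lambda_p(\iota),\ (Z_{p'})_{p'\text{ before }p}\big)\ge m\ln a-\delta.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $S$, the case $S=0$ being trivial. Say that $P$ \emph{fails} if it is nonempty and no seat satisfies \eqref{eqFresh} when placed last. It suffices to show that failure has probability $o(1)$. Indeed, each subset of $P$ is specified by the positions of its seats within the parts of $P$. There are boundedly many such specifications, and each defines an admissible set. If no subset fails, we can build the ordering backwards.

The part $P_1$ of $P$ in the first stage is deterministic. If it is empty, we condition on that stage and use induction. Otherwise let $p$ be its last seat, and suppose that $P$ fails with probability at least $\varepsilon>0$. Put $K=R(\ln|\calH|+m\ln a)$, and take an integer $t>2K/\delta$. By the sunflower lemma there is $T$ such that any $T$ sets of size at most $R$ include $2t$ that form a sunflower, possibly with empty petals.

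Make $T$ copies of the outcome by independently resampling the first-stage colourings from $p$ onwards. By Jensen's inequality, all copies fail with probability at least $\varepsilon^T$. The copies share the labels of $P_1$, the colourings of $P_1\setminus\{p\}$, and all labels and colourings of later stages. Let $c^i$ and $P^i$ be the values of $c_p$ and $P\setminus P_1$ in the $i$-th copy.

Condition on the first stage in all copies, and append $(c^i\circ\iota)_{i\le T}$ to every later label. By induction, with probability $1-o(1)$ the set $\bigcup_iP^i$ has an ordering that satisfies \eqref{eqFresh} for these labels, with $\delta/2$ in place of $\delta$. By the law of large numbers, with probability $1-o(1)$ the joint law of the $c^i\circ\iota$ is within $o(1)$ of uniform. Fix an outcome where both statements hold and all copies fail.

Take a sunflower of $2t$ sets $P^i$. Let $Z$ consist of $\lambda_p(\iota)$ and the $Z_{p'}$ with $p'$ in its core or in $P_1\setminus\{p\}$, using the original labels. Then $\Ent(Z)\le K$.

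If $t$ petals are empty, then the $t$ corresponding variables $c^i\circ\iota$ have joint entropy at least $tm\ln a-K-o(1)$ given $Z$. So in one of these copies, $p$ can be placed last.

Otherwise $t$ petals are nonempty. Let $p_i$ be the last seat of the $i$-th of them in our ordering. By the chain rule, the mutual informations between $c_{p_i}\circ\iota$ and $Z$, each conditioned as in \eqref{eqFresh}, sum to at most $K$. So for some $i$, adding $Z$ to the conditioning costs less than $\delta/2$. The conditioning then includes the data of all other seats of $P$ in that copy, so $p_i$ can be placed last. In both cases some copy does not fail, a contradiction.
\end{proof}

Now let the labels be triangle-free subgraphs $H_p\subseteq\Gamma_M(j)$, and define $\mu_u$ using the product of the weights given by $(H_p,c_p)$, $p\in P$. Consider a proper $q$-colouring of the vertices of $\Gamma_M$ whose tags are distinct. The \emph{heaviest colour} at $u$ is the least colour whose class has maximum $\mu_u$-measure.

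\begin{corollary}\label{corStaged}
Fix $S,R$ and $\eta>0$, take $D$ from Lemma~\ref{lemFair}, and let $M$ be sufficiently large. For every such system and every admissible set of at most $R$ seats, with probability at least $1-\eta$, no proper $q$-colouring has the same heaviest colour at all nodes of a spine.
\end{corollary}

\begin{proof}
A map $\iota:[m]\to[M]$ induces a homomorphism $\Gamma_m\to\Gamma_M$. Pulling back the $H_p$ and $c_p$ preserves the weights of vertices. For any vertex set of $\Gamma_M$ and a uniform $\iota$, the $\mu_u$-measure of its pull-back differs from its own measure by $O(1/m)$ in mean square. This holds uniformly in $M$, since it is an average of bounded terms, each depending on boundedly many values of $\iota$.

Fix $m$ so large that each such difference exceeds $1/(10q)$ with probability at most $1/(8h)$, and Lemma~\ref{lemFair} fails with probability at most $1/4$. Apply Lemma~\ref{lemOrder} with $\delta=1/(16R)$, letting $\lambda_p(\iota)$ be the pull-back of $H_p$. Fix an outcome that has the stated ordering. Compare the pulled-back sequence with the fair play that chooses each graph by the same conditional law, but each colouring uniformly. The relative entropy is at most $R\delta$, so the distance is at most $1/4$. Short plays are padded with graphs having no vertices.

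Suppose that a colour class $U$ is heaviest at all nodes of a spine. For some $\iota$, the conclusion of Lemma~\ref{lemFair} holds, and at each node of the spine both the total mass and the measure of $U$ change by at most $1/(10q)$. Vertices of $\Gamma_M$ with a repeated tag have measure $O(1/M)$. Hence $\mu_u(U)\ge0.8/q$ along the spine. The pull-back of $U$ is then an independent set of measure at least $0.7/q$ along the spine, a contradiction.
\end{proof}

\subsection{The chromatic number}\label{secLower}

\begin{theorem}\label{thmLower}
For suitable $D,M,L$, we have $\chi(G')>q$.
\end{theorem}

\begin{proof}
\emph{Schedules.} A \emph{schedule} for a sort $j$ assigns a stage in $[S]$ to each pair $(u,\nu)$, where $u$ is a node of $\Sigma_j$ and $\nu$ is a fork above $u$, in the following way. Visit the nodes in depth-first order, with children ordered by a fixed order of the combs. If $u$ is left at $\nu$ and $\nu$ is above its parent, then $(u,\nu)$ inherits the parent's stage at $\nu$. Every other pair receives a new stage, larger than all those used so far. At each node we first treat the forks where it is left and then those where it is right, each from shortest to longest.

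Thus the schedules for $j$ correspond to the subsets of $[S]$ of a certain size, and each stage of a schedule belongs to one fork. The restriction $\sigma_u$ of a schedule $\sigma$ to the subtree at $u$ is again a schedule. By Ramsey's theorem, fix $S$ so that for every $q$-colouring of the schedules, some set of stages carries a schedule for every sort, and the colour of a schedule within this set depends only on its sort. There are at most $2^{\ell+S}$ schedules.

\emph{Constants.} Take a uniform proper $2h$-colouring of the adjacency graph of $\Sigma_j$. Its restriction to the subtree at a child is again uniform, and these restrictions are independent given the root colour. The root has fewer than $h$ neighbours in each such subtree, so any two colourings of the subtree admit a common root colour. Hence the joint distribution of the subtree colouring and the root colour is connected.

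Let $\delta(\alpha)\le\alpha$ be valid in Corollary~\ref{corKernel} for all these finitely many distributions. Put $\alpha_0=1$ and $\alpha_{t+1}=\delta(\alpha_t)/q$, and let $n^*$ be the largest order of a skeleton. Let $b$ be the sum of the bounds in that corollary over all these distributions and all $\alpha_t$ with $t\le n^*$. Put
\[
r=2^{\ell+S}b,\qquad R=rS,\qquad\eta=\alpha_{n^*}2^{-\ell-S-1}.
\]
These numbers depend only on $d$. Take $D$ and $M$ from Corollary~\ref{corStaged}. Finally, put
\[
L_s=r\,a^{M2^\ell(L_1+\dots+L_{s-1})},\qquad L=L_S.
\]
This determines $G$. Suppose that $G'$ has a proper $q$-colouring, and fix one.

\emph{Choosing blocks.} We build a staged system. At stage $s$, for each fork $\nu$, we will have a set $X_{s,\nu}\subseteq\calB_\nu$ of at most $r$ samples, determined by the colourings of the earlier stages. Let $\calY$ be the union of these sets over all outcomes of the earlier stages, or any one sample if this union is empty. Inductively, each earlier stage $s'$ has at most $2^\ell L_{s'}$ seats, so $|\calY|\le L_s$. Apply Lemma~\ref{lemHat} to $\calY$, and give its seats independent uniform colourings. They determine an index $i_{s,\nu}$. The seats of stage $s$ are those obtained for all forks, listed fork by fork.

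Let $\sigma$ be a schedule for $j$ whose stages have been built. For each \emph{coordinate} $(\nu,B)$ with $B\in\calB_\nu$, take an independent uniform proper $2h$-colouring of $\Sigma_j$, and call this family $z$. It gives words to the nodes of $\Sigma_j$. Give $u$ the index $i_{s,\nu}$ at $\nu$, where $s=\sigma(u,\nu)$. Label each node of a vertex of $\Gamma_M(j)$ with the indices and words of the skeleton node under it. Conditions (a) and (b) hold, so erasure gives a homomorphism $\Gamma_M(j)\to G$.

Suppose that stage $s$ belongs to $\nu$ in $\sigma$. The input of a seat $p$ for $(s,\nu)$ is a triangle-free spanning subgraph of a $\nu$-block. Let $H_p$ be its pull-back to the vertices over those nodes $u$ that are left at $\nu$ and have $\sigma(u,\nu)=s$. All other seats get the graph with no vertices. Let $P$ consist of the seats of the samples in $X_{s,\nu}$, for all such pairs $(s,\nu)$. It is admissible and has size at most $R$.

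For fixed $\sigma$ and $z$, the graphs $H_p$ are valid labels for a staged system. Indeed, by Lemma~\ref{lemHat}(ii), the input of $p$ is determined by the earlier seats of its stage. For a node $u$ as above, the stages of $\sigma_u$ up to $s$ belong exactly to the forks whose indices are reset when $\nu$-blocks are identified. All other indices in this subtree are determined by later stages.

The weights of the seats in $P$, and the pull-back of our colouring of $G'$, now define a heaviest colour at each node $u$. It is the same in $\sigma$ as in $\sigma_u$, since seats at stages outside $\sigma_u$ have weight $1$ on that subtree.

We define an event $E(\sigma)$ in the space of $z$, and a colour $\tau(\sigma)$, by induction on the sort. Intersect the events $E(\sigma_u)$ over the children $u$ of the root. Let $\tau(\sigma)$ be a colour that is most often heaviest at the root on this intersection, and let $E(\sigma)$ be the part of the intersection where it is heaviest. Let $J(\sigma)$ be the union of the sets given by Corollary~\ref{corKernel} for $\mathbf1_{E(\sigma)}$, over all the distributions and values $\alpha_t$ above to which it applies. So $|J(\sigma)|\le b$. We complete the recursion by putting
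\[
X_{s,\nu}=\{B:(\nu,B)\in J(\sigma)\text{ for some schedule $\sigma$ with all stages less than }s\}.
\]

\emph{Claim 1. Suppose that $B\in X_{\sigma(u,\nu),\nu}$ for every node $u$ that is right at $\nu$. Then $E(\sigma)$ does not depend on the coordinate $(\nu,B)$.}

We show by induction on rank that changing this coordinate does not change the product weight of a vertex $y$ of $\Gamma_M$, nor its image in $G$ if that weight is positive. The heaviest colours, and hence $E(\sigma)$, are then unchanged.

If a child of $y$ has weight zero, so does $y$. Otherwise all proper descendants of $y$ have positive weights and unchanged images. The only thing in the image of $y$ that could change is the letter $z_\nu(B)$ at its root. So let $y$ lie over a node $u$ that is right at $\nu$, and put $s=\sigma(u,\nu)$. Consider an adjacent descendant $y'$ that is left at $\nu$. By the definition of a comb, all sorts smaller than that of $y$ on the path through $y'$ are left at $\nu$. Hence the skeleton node under $y'$ inherits the stage $s$ at $\nu$. The seat of $B$ at this stage gives $y'$ positive weight, so by Lemma~\ref{lemHat}(i) the image of $y'$ is $B$-selected. Thus the letter is erased. The image of $y$, and therefore its weight, is unchanged.

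\emph{Claim 2. If $\sigma$ is a schedule for $j$, then $\Pr_z[E(\sigma)]\ge\alpha_{|\Sigma_j|}$.}

This is clear if the root has no children. Otherwise let $u_1,\dots,u_n$ be the children in order, and let $t$ be the largest order of their subtrees. By induction, each $E(\sigma_{u_i})$ has probability at least $\alpha_t$. A node never inherits a stage at a fork where it is right. So for $i<i'$, every such stage in $\sigma_{u_{i'}}$ exceeds all stages of $\sigma_{u_i}$. By Claim~1, $E(\sigma_{u_{i'}})$ does not depend on the coordinates in $J(\sigma_{u_i})$.

Now use downward induction on $i$. Apply Corollary~\ref{corKernel} with $g_1=\mathbf1_{E(\sigma_{u_i})}$, and with $g_2$ the probability of $\bigcap_{i'>i}E(\sigma_{u_{i'}})$ given the root colours in $z$. The subtrees are independent given these colours, so
\[
\Pr\Big[\bigcap_{i'\ge i}E(\sigma_{u_{i'}})\Big]\ge\alpha_{t+n-i}.
\]
Hence $\Pr[E(\sigma)]\ge\alpha_{t+n-1}/q\ge\alpha_{t+n}$. As $t+n\le|\Sigma_j|$, the claim follows.

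\emph{Conclusion.} Call $(\sigma,z)$ \emph{bad} if some spine has the same heaviest colour at all its nodes. Fix any outcome of the staged system. By the choice of $S$ and Lemma~\ref{lemComb}, there are a schedule $\sigma$ and a spine along which $\tau(\sigma_u)$ is constant. Then $(\sigma,z)$ is bad for all $z\in E(\sigma)$. So for every outcome, Claim~2 gives
\[
\sum_\sigma\Pr\nolimits_z[(\sigma,z)\text{ is bad}]\ge\alpha_{n^*}.
\]
But by Corollary~\ref{corStaged}, each fixed pair $(\sigma,z)$ is bad with probability at most $\eta$. The expectation of the sum is thus at most $2^{\ell+S}\eta=\alpha_{n^*}/2$, a contradiction.
\end{proof}

Theorems~\ref{thmUpper} and~\ref{thmLower} together prove Theorem~\ref{thmMain}.

\section{Concluding remarks}

It is shown in \cite{Raj} that a triangle-free subgraph $H$ of $G$ forces the line graph of $G$ to have track number at least $\lg\lg\chi(H)+1$. For complete graphs this gives $(1-o(1))\lg\lg\chi(G)$. For the graphs of Theorem~\ref{thmMain} it gives at most $(\frac12+o(1))\lg\lg\chi(G)$, whichever $H$ is chosen.

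R\"odl's function is now known to lie between a quasi-polynomial and an exponential. Our construction cannot close this gap. Label each edge of $G'$ by a binary digit in which the positions of its two sorts in the comb of its shape differ. Every triangle lies on one $A$-path, so this splits $G'$ into $O(\lg h)$ triangle-free graphs, and hence $\chi(G')\le h^{O(\lg h)}$. We leave open whether $f(k)\ge\exp(k^c)$ for some $c>0$.

\end{document}
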